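\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Recurrence for all polygonal outer billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}

\begin{document}

\maketitle
\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt}

\begin{abstract}
We prove that for the outer billiard about any convex $n$-gon the non-recurrent points form a set of Hausdorff dimension at most $2-\frac1n$. In particular almost every orbit is recurrent, and the orbits escaping to infinity have zero measure. We also obtain polynomial estimates on return times. No arithmetic condition on the polygon is needed.
\end{abstract}

\section{Overview}

Let $P$ be a compact convex polygon with $n$ sides and non-empty interior. From a point $x\notin P$ draw the ray which touches $P$ and has $P$ on its right. If this ray meets $P$ in a single vertex $v$, put $T(x)=2v-x$. The \textit{outer billiard map} $T$ is injective and preserves the Lebesgue measure $\lambda$. We call $x$ \textit{regular} if $T^kx$ is defined for all $k\geq 0$. The non-regular points outside $P$ lie on countably many lines. A regular point is \textit{recurrent} if $\liminf |T^kx-x|=0$, and \textit{escaping} if $|T^kx|\to\infty$.

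The same map is defined for any convex table. Neumann [11] and Moser [10] asked whether its orbits can be unbounded. For sufficiently smooth tables of positive curvature they cannot [4]. For polygons the known answers depend on arithmetic.

Suppose that the sides of $P$ have $m$ different directions, and order these directions cyclically. Any two consecutive directions determine a parallelogram circumscribed about $P$. Let $A_1,\dots,A_m$ be the areas of these parallelograms, and define the \textit{rank} of $P$ by
$$r=\dim_{\mathbb Q}\ \mathrm{span}_{\mathbb Q}\{1/A_1,\dots,1/A_m\}.$$
Thus $1\leq r\leq m\leq n$. Polygons of rank one are called \textit{quasi-rational}.

\begin{thm}[Vivaldi--Shaidenko, 1987; Ko{\l}odziej, 1989; Gutkin--Sim\'anyi, 1992]
For a quasi-rational polygon all orbits are bounded.
\end{thm}

See [18], [8], [7]. Schwartz [14] showed that this fails without an arithmetic assumption.

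\begin{thm}[Schwartz, 2009]
For every irrational $A\in(0,1)$ the kite with vertices $(-1,0)$, $(0,\pm1)$, $(A,0)$ has an unbounded orbit.
\end{thm}

These orbits lie on a countable family of lines, so they are invisible to $\lambda$. For a table with corners and a curved side the instability can be much stronger [3].

\begin{thm}[Dolgopyat--Fayad, 2009]
For the half-disc there is a non-empty open set of escaping points.
\end{thm}

This leaves the following form of the Moser--Neumann question.

\textit{Can a set of positive measure escape to infinity for a polygon? More generally, does Poincar\'e recurrence hold for every polygonal outer billiard?}

Recurrence almost everywhere is known when almost all orbits are known to be bounded. This covers quasi-rational polygons, trapezoids [5], and the Penrose kite, for which Schwartz [16] proved with computer assistance that the union of the unbounded orbits has dimension $1$. Recently Li [9] showed that escaping orbits have zero measure for a countable family of circular sectors. For an arbitrary polygon Culter's theorem [17] provides periodic orbits. We know of no earlier result on almost every orbit of an arbitrary polygon, or even of an arbitrary kite. The difficulty is that the phase space has infinite measure, and for $r>1$ there need not be any large bounded invariant region surrounding the table.

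We take our approach from Scheglov's work [12] on inner billiards in irrational right triangles, which is partly motivated by [2]. There the phase space is an infinite chain of rhombi. Diophantine approximation provides narrow gaps in the chain at a controlled distance, a beam is trapped between two gaps, and a measure count forces it to return in polynomial time.

Here the role of a gap is played by a necklace of copies of $P$ which almost closes up. We show that the region inside such a necklace is invariant up to a set whose area is linear in the closing error. This gives recurrence. To pass from measure to dimension, we show that the points which have not yet returned are covered by convex polygons of small total area and controlled total perimeter.

The aim of the paper is to prove the following two theorems.

\begin{thm}\label{main}
For any convex $n$-gon of rank $r$, the points outside $P$ which are not recurrent form a set of Hausdorff dimension at most $2-\frac1r\leq 2-\frac1n$. In particular almost every point is recurrent, and the escaping points have zero measure. For a residual set of convex $n$-gons this dimension is at most $1$.
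\end{thm}

\begin{thm}\label{time}
For any convex polygon of rank $r$ and any disc $B$ there is a constant $C$ such that for every measurable set $E\subset B$ of regular points and every $N\geq1$
$$\lambda\{x\in E:\ T^{2k}x\notin E \text{ for } 1\leq k\leq N\}\leq C N^{-\frac1{2r-1}}.$$
Moreover, almost every $x\notin P$ satisfies $\ \liminf\limits_{k\to\infty} k^{\frac1{4r-2}}\,|T^{2k}x-x|<\infty$.
\end{thm}

We do not claim that almost every orbit is bounded, or that the exponents are sharp.

Several ingredients have a history. The strips of Section 2 and the exact necklaces of Section 3 come from [18], [7], [15]. Approximate necklaces are used in [17] to produce periodic orbits. Goetz and Quas [6] proved recurrence for a different family of piecewise isometries of the plane, also by approximating rational systems. Schmeling and Troubetzkoy [13] used narrow gaps for dimension estimates in the one-dimensional setting of inner billiards. The last assertion of Theorem \ref{time} is modelled on Boshernitzan's theorem [1] for finite measures. The proofs below use none of these results.

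\section{Strips and the motion far from the polygon}

We work with $U=T^2$. Write $[u,v]$ for the determinant of two vectors, $D$ for the diameter of $P$, and $\|t\|$ for the distance from $t$ to the nearest integer. The letters $c,C$ denote positive constants which depend only on $P$ and on a fixed disc or square when one is present. The vector $Ux-x$ is twice a difference of two vertices, so $|Ux-x|\leq 2D$.

For a unit vector $\omega$ not parallel to a side, let $a(\omega)$ and $b(\omega)$ be the vertices at which $[\omega,\cdot\,]$ attains its minimum and its maximum on $P$. Let $x$ be regular, and let $v,v'$ be the vertices used at the first two steps of its orbit. Let $\omega$ be the direction of $x-v$ and $\omega'$ the direction of $v'-Tx$. By the definition of $T$,
$$v=a(\omega),\qquad v'=b(\omega'),\qquad Ux=x+2\big(b(\omega')-a(\omega)\big).$$
Both $\omega$ and $\omega'$ differ from $x/|x|$ by $O(1/|x|)$.

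Fix one of the $2m$ unit vectors $d$ parallel to the sides. Put
$$y(x)=[d,x]-\min_P\,[d,\cdot\,],\qquad w=\max_P y .$$
Let $a^-,b^-$ be the values of $a(\omega),b(\omega)$ for $\omega$ just before $d$ in the counterclockwise order, and let $a^+,b^+$ be their values just after $d$. Then $y(a^\pm)=0$ and $y(b^\pm)=w$. It may happen that $a^-=a^+$ or $b^-=b^+$.

Let $x$ be far away, with direction close to $d$. Then $v\in\{a^-,a^+\}$ and $v'\in\{b^-,b^+\}$. Hence $[d,\omega]$ has the sign of $y(x)$. Since $y(Tx)=-y(x)$, the number $[d,\omega']$ has the sign of $w+y(x)$. Therefore
\begin{equation}\label{far}
Ux-x=\begin{cases}
2(b^--a^-), & y(x)<-w,\\
2(b^+-a^-), & -w<y(x)<0,\\
2(b^+-a^+), & 0<y(x).
\end{cases}
\end{equation}
In all three cases $y(Ux)=y(x)+2w$.

For each $d$ consider the two rays $y=-w$ and $y=0$ going to infinity in the direction $d$. To each of them we attach a pair of vertices, an open strip, and a vertex called the \textit{pivot}:
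$$\begin{array}{c|c|c|c}
\text{ray} & \text{pair} & \text{strip} & \text{pivot}\\ \hline
y=-w & (a^-,b^+) & -w<y<w & a^-\\
y=0 & (a^+,b^+) & 0<y<2w & b^+
\end{array}$$
Number all $4m$ rays counterclockwise by $j\in\mathbb Z/4m\mathbb Z$. Denote the data of the $j$-th ray by $d_j$, $w_j$, $(a_j,b_j)$, $\Sigma_j$ and the pivot $p_j$, and put $V_j=2(b_j-a_j)$. The pair which precedes $(a^-,b^+)$ in this list is $(a^-,b^-)$. So the table gives the following two properties.

$1)$ $[d_j,V_{j-1}]=[d_j,V_j]=2w_j$, which is the width of $\Sigma_j$. In particular the translates of $\Sigma_j$ by integer multiples of $V_{j-1}$ are disjoint, and the same holds for $V_j$.

$2)$ The pivot $p_j$ belongs to both pairs $(a_{j-1},b_{j-1})$ and $(a_j,b_j)$, and lies on the middle line of $\Sigma_j$. The polygon $P$ lies between the middle line and one boundary line of $\Sigma_j$. The other vertex of each pair lies on that boundary line.

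For large $\rho$ the rays cut the set $|x|>\rho$ into $4m$ open regions. Let $\mathcal D_j$ be the region between the $j$-th and the $(j+1)$-st ray.

\begin{Lemma}\label{motion}
If $\rho$ is large enough, the following holds.

a) If $x\in\mathcal D_j$ is regular, then $Ux=x+V_j$.

b) If moreover $Ux\in\mathcal D_k$ with $k\neq j$, then $k=j+1$ or $k=j+2$, and $Ux\in\Sigma_l$ for all $l$ with $j<l\leq k$.

c) $c|x|\leq [x,V_j]\leq C|x|$ for all $x\in \mathcal D_j$.
\end{Lemma}

\begin{proof}
Fix a small $\eta>0$. Suppose that the direction of $x$ is at distance at least $\eta$ from all the $d_j$. For large $|x|$ the directions $\omega$, $\omega'$ and $x/|x|$ then lie in the same open arc between consecutive vectors $d_j$. This gives a). A step of length at most $2D$ cannot reach any of the rays, so b) is empty in this case.

Suppose that the direction of $x$ is within $\eta$ of some $d$. Then a) is formula (\ref{far}). Since $y$ increases by $2w$, the region can change only in the following ways.
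\begin{itemize}
\item $y(x)<-w<y(Ux)<0$. The first ray is crossed, and $Ux$ lies in the first strip.
\item $y(x)<-w$ and $0<y(Ux)<w$. Both rays are crossed, and $Ux$ lies in both strips.
\item $-w<y(x)<0$ and $w<y(Ux)<2w$. The second ray is crossed, and $Ux$ lies in the second strip.
\end{itemize}
This proves b).

The direction of a point $x\in\mathcal D_j$ is within $O(1/\rho)$ of the closed arc from $d_j$ to $d_{j+1}$, which may be a single point. For $\omega$ on this arc, $[\omega,V_j]$ is twice the width of $P$ across $\omega$. This width is bounded below by a positive constant, which gives c).
\end{proof}

We fix such a $\rho$ for the rest of the paper.

\section{Necklaces with narrow gaps}

The $j$-th \textit{necklace} is the set
$$\mathcal N_j=\bigcup_{k\in\mathbb Z}\Big(\big(P\cup(2a_j-P)\big)+kV_j\Big).$$
It is a chain of copies of $P$ and $-P$, strung along the line through $a_j$ and $b_j$. Since $2b_j-P=(2a_j-P)+V_j$, one may replace $a_j$ by $b_j$ in this definition. We fill in one side of the chain and put
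$$H_j=\{x:\ [x-a_j,V_j]\leq0\},\qquad \Omega_j=H_j\cup\mathcal N_j.$$
The set $\Omega_j$ is invariant under translation by $V_j$.

\begin{Lemma}\label{match}
$\Sigma_j\cap\Omega_{j-1}=\Sigma_j\cap\Omega_j$.
\end{Lemma}

\begin{proof}
Put $K=P\cup(2p_j-P)$. By property 2), the necklace $\mathcal N_{j-1}$ is the union of the translates of $K$ by multiples of $V_{j-1}$, and $\mathcal N_j$ is the union of its translates by multiples of $V_j$. The set $K$ lies in the closure of $\Sigma_j$. By property 1), its non-trivial translates miss $\Sigma_j$. So both necklaces meet $\Sigma_j$ exactly in $\Sigma_j\cap K$.

Let $e$ and $e'$ be the vertices of the two pairs other than $p_j$. The half-planes $H_{j-1}$ and $H_j$ are bounded by the lines $p_je$ and $p_je'$. By property 1), each of them meets any line parallel to $d_j$ in a ray pointing in the direction $-d_j$. Hence inside $\Sigma_j$ they can differ only on the triangle $p_jee'$, which may be degenerate, and on its reflection in $p_j$. By convexity both triangles lie in $K$.
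\end{proof}

Now we move the necklaces away from the polygon. For $R>0$ put
$$W_j=\frac{2R}{w_j}\,d_j,\qquad \varepsilon(R)=\sum_{i=1}^m\Big\|\frac R{A_i}\Big\|.$$
By property 1) we have $[W_j,V_j]=[W_{j+1},V_j]=4R$. Hence $W_{j+1}-W_j=t_jV_j$ for some real $t_j$. If $d_{j+1}=d_j$, then $t_j=0$. Otherwise
$$4R\,t_j=[W_j,W_{j+1}]=4R^2\,\frac{[d_j,d_{j+1}]}{w_jw_{j+1}}=\frac{4R^2}{A_i},$$
where $A_i$ is the area of the circumscribed parallelogram with sides parallel to $d_j$ and $d_{j+1}$. In both cases
\begin{equation}\label{shift}
W_{j+1}-W_j=t_jV_j,\qquad \|t_j\|\leq\varepsilon(R).
\end{equation}

We define the \textit{trap} $\mathcal T_R$ and its \textit{gap} $G_R$ by
$$\mathcal T_R=\{|x|\leq\rho\}\cup\bigcup_j\Big(\overline{\mathcal D_j}\cap(\Omega_j+W_j)\Big),$$
$$G_R=\{x\in\mathcal T_R:\ x \text{ is regular and } Ux\notin\mathcal T_R\}.$$
A point of $\mathcal D_j$ belongs to $\mathcal T_R$ if and only if it belongs to $\Omega_j+W_j$.

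\begin{Lemma}\label{gap}
For all large $R$
$$\{|x|\leq cR\}\subset\mathcal T_R\subset\{|x|\leq CR\},\qquad \lambda(G_R)\leq 16mD^2\,\varepsilon(R).$$
\end{Lemma}

\begin{proof}
The necklace $\mathcal N_j$ stays within a bounded distance of the boundary of $H_j$. So $\Omega_j+W_j$ contains the half-plane $[x,V_j]\leq4R-C$ and is contained in the half-plane $[x,V_j]\leq 4R+C$. Together with Lemma \ref{motion} c) this gives the two inclusions.

Assume that $cR>\rho+2D$, and let $x\in G_R$. Then $|Ux|>cR$, so both $x$ and $Ux$ lie outside the disc of radius $\rho$. After discarding a null set we may assume that neither of them lies on one of the rays. Let $x\in\mathcal D_j$ and $Ux\in\mathcal D_k$.

We have $x\in\Omega_j+W_j$, and hence $Ux=x+V_j\in\Omega_j+W_j$. On the other hand $Ux\notin\Omega_k+W_k$. So $k\neq j$, and by Lemma \ref{motion} b) there is an index $l$ such that
$$Ux\in\Sigma_l,\qquad Ux\in\Omega_{l-1}+W_{l-1},\qquad Ux\notin\Omega_l+W_l.$$
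Translation by $W_l$ preserves $\Sigma_l$. So by Lemma \ref{match} the last condition may be replaced by $Ux\notin\Omega_{l-1}+W_l$. Thus, up to a null set, $U(G_R)$ is contained in the union of the $4m$ sets
$$Z_l=\Sigma_l\cap\Big((\Omega_{l-1}+W_{l-1})\setminus(\Omega_{l-1}+W_l)\Big).$$

It remains to estimate $\lambda(Z_l)$. Write $V=V_{l-1}$ and $P^*=2a_{l-1}-P$. By (\ref{shift}) and the periodicity of $\Omega_{l-1}$,
$$\Omega_{l-1}+W_l=\Omega_{l-1}+W_{l-1}+tV\qquad\text{with } |t|\leq\varepsilon(R).$$
The half-plane $H_{l-1}$ is invariant under translation by $tV$. Therefore $Z_l$ is covered by the sets $Y+W_{l-1}+qV$, $q\in\mathbb Z$, where
$$Y=\big(P\setminus(P+tV)\big)\cup\big(P^*\setminus(P^*+tV)\big).$$
Each chord of $P$ or $P^*$ parallel to $V$ contributes a length of at most $|t||V|$ to the corresponding difference. So $\lambda(Y)\leq2|t||V|D\leq4D^2\varepsilon(R)$. The translates of $\Sigma_l$ by multiples of $V$ are disjoint, which gives $\lambda(Z_l)\leq\lambda(Y)$. Since $U$ preserves $\lambda$, the lemma follows.
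\end{proof}

\textbf{Remark 1.} When $\varepsilon(R)=0$ the necklaces close up exactly. This is the mechanism behind Theorem 1. The point of Lemma \ref{gap} is that its constant does not grow with $R$. The trap has a boundary of length of order $R$, but it leaks only through $4m$ sets of area $O(\varepsilon(R))$.

Next we find out how far one has to go to meet a narrow gap.

\begin{Lemma}\label{dirichlet}
If $r=1$, then $\varepsilon(R)=0$ for arbitrarily large $R$. If $r\geq2$, then for every $R_0>0$ there is a constant $C$ such that for each $L\geq C$ some $R\in[R_0,L]$ satisfies
$$\varepsilon(R)\leq CL^{-\frac1{r-1}}.$$
In particular, for $r\geq 2$ we have $\varepsilon(R)\leq CR^{-\frac1{r-1}}$ for arbitrarily large $R$.
\end{Lemma}

\begin{proof}
The additive group generated by the numbers $1/A_i$ is free of rank $r$. Let $\beta_1,\dots,\beta_r$ be a basis with $\beta_1>0$. If $r=1$, take for $R$ any positive integer multiple of $1/\beta_1$.

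Let $r\geq2$. Fix an integer $M\geq\beta_1R_0$, and let $J$ be the largest integer with $MJ^{r-1}\leq\beta_1L$. By Dirichlet's theorem there is an integer $1\leq q\leq J^{r-1}$ with $\|q\beta_i/\beta_1\|\leq1/J$ for $i=2,\dots,r$. Put $R=Mq/\beta_1$. Then $R\in[R_0,L]$ and $\|R\beta_i\|\leq M/J$ for all $i$. Each $1/A_i$ is a fixed integer combination of the basis elements. So $\varepsilon(R)\leq C/J\leq CL^{-1/(r-1)}$.

Finally, $\varepsilon$ is continuous and has no positive zeros when $r\geq2$. So these values of $R$ tend to infinity with $L$.
\end{proof}

\section{Returns inside the trap}

We will use the following consequence of the injectivity of $U$ several times. Suppose that $x,x'$ belong to a set $E$ and $0\leq k\leq l$. Then
\begin{equation}\label{tower}
U^kx=U^lx'\ \text{ and }\ U^ix'\notin E\text{ for }1\leq i\leq l\quad\Longrightarrow\quad k=l,\ x=x'.
\end{equation}
Indeed, $U^{l-k}x'=x\in E$, which forces $l=k$.

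\begin{Lemma}\label{trap}
Let $R$ be large, $N\geq1$, and let $E\subset\mathcal T_R$ be measurable. Let $F$ be the set of regular points $x\in E$ whose $U$-orbit either leaves $\mathcal T_R$ before returning to $E$, or does not return to $E$ at the times $1,\dots,N$. Then
$$\lambda(F)\leq C\Big(\varepsilon(R)+\frac{R^2}N\Big).$$
\end{Lemma}

\begin{proof}
Let $F'\subset F$ consist of the points which leave the trap before returning. For $x\in F'$ let $k(x)$ be the least $k\geq 0$ with $U^{k+1}x\notin\mathcal T_R$. The map $x\mapsto U^{k(x)}x$ sends $F'$ into $G_R$, and it is injective by (\ref{tower}). It is a translation on each of countably many measurable pieces of $F'$. Hence $\lambda(F')\leq\lambda(G_R)$.

The sets $U^k(F\setminus F')$, $0\leq k\leq N$, lie in $\mathcal T_R$, and by (\ref{tower}) they are disjoint. So $\lambda(F\setminus F')\leq\lambda(\mathcal T_R)/N$. Now apply Lemma \ref{gap}.
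\end{proof}

\begin{proof}[Proof of Theorem \ref{time}]
Choose $R_0$ so that Lemmas \ref{gap} and \ref{trap} apply and $B\subset\mathcal T_R$ for all $R\geq R_0$. It is enough to consider large $N$.

If $r=1$, fix $R\geq R_0$ with $\varepsilon(R)=0$. Lemma \ref{trap} gives the bound $C/N$. If $r\geq2$, take $R$ from Lemma \ref{dirichlet} with $L=N^{\frac{r-1}{2r-1}}$. Then both $\varepsilon(R)$ and $R^2/N$ are at most $CN^{-\frac1{2r-1}}$, and Lemma \ref{trap} gives the first assertion.

For the second assertion put $\gamma=\frac1{4r-2}$ and $\delta_N(x)=\min_{1\leq k\leq N}|U^kx-x|$. Fix $M>1$. For large $N$ we can cover $B$ by at most $CN^{2\gamma}/M^2$ squares of side $MN^{-\gamma}$. Apply the first assertion to the regular points of $B$ in each square. Summing, we get
$$\lambda\{x\in B:\ N^\gamma\delta_N(x)>2M\}\leq \frac{CN^{2\gamma}}{M^2}\cdot N^{-2\gamma}=\frac C{M^2},$$
with $C$ independent of $M$. By Fatou's lemma the same bound holds for the set where $\liminf N^\gamma\delta_N>2M$. As $M$ and $B$ are arbitrary, $\liminf N^\gamma\delta_N(x)<\infty$ for almost every $x$.

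If such an $x$ is periodic, there is nothing to prove. Otherwise take a sequence of $N$ along which $N^\gamma\delta_N(x)$ is bounded. The times $k\leq N$ which realize $\delta_N(x)$ tend to infinity, and for them $k^\gamma|U^kx-x|\leq N^\gamma\delta_N(x)$.
\end{proof}

To estimate the dimension we need to know the shape of the set in Lemma \ref{trap}. For an open square $Q$ put
$$X_Q=\{x\in Q:\ x\text{ is regular and }U^kx\notin Q\text{ for all }k\geq1\}.$$

\begin{Lemma}\label{cells}
For all large $R$ and all $N\geq1$, the set $X_Q$ is covered by countably many lines and by finitely many convex polygons $K$ such that
$$\sum_K\lambda(K)\leq C\Big(\varepsilon(R)+\frac{R^2}N\Big),\qquad \sum_K\mathrm{per}(K)\leq CR.$$
Here $\mathrm{per}$ denotes the perimeter, and $C$ does not depend on $R$ or $N$.
\end{Lemma}

\begin{proof}
Let $R$ be so large that $Q\subset\mathcal T_R$. Let $S$ be an open square of side at most $CR$ which contains $\mathcal T_R$. Let $\mathcal L$ consist of the following lines: the lines of the sides of $P$, their images under the point reflections in the vertices of $P$, and the lines of the sides of $Q$ and $S$. The number of these lines is bounded independently of $R$.

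The lines of $\mathcal L$ cut the plane into open convex \textit{cells}. Each cell lies either inside or outside each of $P$, $Q$, $S$. On a cell outside $P$ the map $T$ is a single point reflection, and the image of the cell misses the lines of the sides of $P$. So $U$ is defined and is a translation on every such cell.

The points whose $U$-orbit meets a line of $\mathcal L$ lie on countably many lines, and we discard them. For a remaining point $x\in X_Q$ let $\tau$ be the least $k\leq N$ with $U^kx\notin S$. If there is no such $k$, put $\tau=N$. Let $\Delta_k$ be the cell containing $U^kx$, and put
$$K=\{x':\ U^kx'\in\Delta_k\text{ for }0\leq k\leq\tau\}.$$
Each $U^k$ with $k\leq\tau$ is a translation on $K$, and $K$ is an intersection of translates of the cells $\Delta_k$. So $K$ is an open convex polygon and $x\in K\subset Q$. The time $\tau=\tau(K)$ is the same for all points of $K$, and none of them returns to $Q$ at the times $1,\dots,\tau$. There are finitely many such polygons, and any two of them are equal or disjoint.

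Every regular point of $K$ belongs to the set $F$ of Lemma \ref{trap} with $E=Q$. This gives the estimate on the total area.

Now consider the \textit{floors} $U^kK$, where $K$ runs over our polygons and $0\leq k\leq\tau(K)$. By (\ref{tower}) they are pairwise disjoint open convex polygons. They all lie within distance $2D$ of $S$. Each side of $K$ is cut out by one of the conditions $U^kx'\in\Delta_k$. So the translation $U^k|_K$ carries it to a side of the floor $U^kK$ which lies on a line of $\mathcal L$.

Different sides of the polygons $K$ give different pairs consisting of a floor and a side of that floor. Since the floors are disjoint, almost every point of a line lies on a side of at most two floors, one in each half-plane. Hence the total perimeter is at most twice the total length of the lines of $\mathcal L$ within distance $2D$ of $S$. This length is at most $CR$.
\end{proof}

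\textbf{Remark 2.} It is essential that the perimeter bound does not depend on $N$. An orbit may stay in the trap for a very long time, but each piece of a discontinuity line is used at most twice.

\begin{Lemma}\label{dim}
Let $\kappa>0$, and suppose that $\varepsilon(R)\leq CR^{-\kappa}$ for arbitrarily large $R$. Then the non-recurrent points form a set of Hausdorff dimension at most $s=1+\frac1{1+\kappa}$.
\end{Lemma}

\begin{proof}
The non-regular points lie on countably many lines. A regular point which is not recurrent satisfies $\inf_{k\geq1}|T^kx-x|>0$. So it belongs to $X_Q$ for some square $Q$ with rational vertices, and it is enough to estimate the dimension of one set $X_Q$.

Let $K$ be a convex polygon of diameter $\ell$, and let $h$ be its width in the direction perpendicular to a diameter. Then $K$ lies in an $\ell\times h$ rectangle, and
$$h\leq\ell\leq\mathrm{per}(K),\qquad h^2\leq\ell h\leq2\lambda(K).$$
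So $K$ is covered by at most $2\ell/h$ squares of side $h$. Since $1<s<2$, the sum of the $s$-th powers of their diameters is at most
$$4\ell h^{s-1}=4\ell^{2-s}(\ell h)^{s-1}\leq 8\,\mathrm{per}(K)^{2-s}\lambda(K)^{s-1}.$$

Take a sequence $R\to\infty$ with $\varepsilon(R)\leq CR^{-\kappa}$, and apply Lemma \ref{cells} with $N=\lceil R^{2+\kappa}\rceil$. Remove from $X_Q$ all the exceptional lines which arise along this sequence. They are countably many, so their union has zero $s$-dimensional Hausdorff measure.

For each $R$ in the sequence, the rest of $X_Q$ is covered by squares of side at most $CR^{-\kappa/2}$. By H\"older's inequality, the sum of the $s$-th powers of their diameters is at most
$$8\Big(\sum_K\mathrm{per}(K)\Big)^{2-s}\Big(\sum_K\lambda(K)\Big)^{s-1}\leq CR^{\,2-s-\kappa(s-1)}=C.$$
Thus $X_Q$ has finite $s$-dimensional Hausdorff measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
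If $r\geq2$, then by Lemma \ref{dirichlet} we may apply Lemma \ref{dim} with $\kappa=\frac1{r-1}$. This gives
$$s=1+\frac{r-1}r=2-\frac1r.$$
If $r=1$, then Lemma \ref{dim} applies with every $\kappa$, and the dimension is at most $1=2-\frac1r$. A planar set of dimension less than $2$ has zero measure, and an escaping point is not recurrent.

It remains to consider generic polygons. The convex $n$-gons without parallel sides form an open dense set, and on it the areas $A_i$ depend continuously on the vertices. For $k\in\mathbb N$ let $\mathcal O_k$ be the set of such $n$-gons for which $\varepsilon(R)<R^{-k}$ for some $R>k$. This set is open. It is also dense, because a polygon with rational vertices has rational $A_i$ and hence rank one. For a polygon in the residual set $\bigcap_k\mathcal O_k$, Lemma \ref{dim} applies with every $\kappa$. So its non-recurrent points have dimension at most $1$.
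\end{proof}

\end{document}
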